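# Harish-Chandra characters of $p$-adic and mod $p$ representations of $p$-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a character, defined on the whole regular set, to every admissible locally analytic or mod $p$ representation of a $p$-adic reductive group that satisfies a nilpotence condition. The condition passes to subquotients. It holds for smooth representations of finite length in characteristic zero, for Orlik-Strauch representations, and for the locally analytic vectors and the reductions of admissible Banach representations with an infinitesimal character. Characters are additive, extend those of Harish-Chandra, and commute with change of coefficients. In particular, the character of a unitary Banach representation is integral and reduces to the character of its reduction. We compute characters for the principal series and for the $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$.

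**Contents.** I. Microlocalization (§§1-2). II. Traces (§§3-5). III. Characters of admissible representations (§§6-10).

## Introduction

By work of Howe and Harish-Chandra ([9], [10]), a smooth complex representation of finite length of a $p$-adic reductive group $G$ has a character, which is a locally constant class function on the set $G^{\mathrm{reg}}$ of regular semisimple elements. Its construction begins by averaging against a Haar measure to obtain operators of finite rank. This step is unavailable for the representations of the $p$-adic Langlands program: locally analytic representations, Banach representations, and smooth representations in characteristic $p$.

For locally analytic representations Diepholz [5] proposed a substitute, the $\mathfrak n$-character. It lives on a compact subgroup of a split torus and depends on a minimal parabolic subgroup. He compared it with the smooth theory and established its existence for certain principal series. In characteristic $p$, the graded Brauer characters of Ardakov and Wadsley [1] concern elements of finite order prime to $p$.

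We construct a single character theory for all three kinds of representations, at all regular elements, compact or not, and for every $p$. Let $K|\mathbb Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. The term *nilpotent* is explained in Definition 5.1.

**Theorem A.** Let $V$ be a nilpotent admissible representation of $G$ which is locally analytic over $K$, or smooth over $\mathbb F$, or a flat family over a complete noetherian local ring with finite residue field of characteristic $p$. There is a canonical class function $\Theta_V$ on $G^{\mathrm{reg}}$, with values in the coefficient ring, with the following properties.

(i) In the three cases $\Theta_V$ is locally analytic, locally constant and continuous, respectively. In the first case, if $V$ has an infinitesimal character, then $\Theta_V$ is an eigenfunction of $Z(\mathfrak g)$ for that character.

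(ii) $\Theta_V$ is additive in exact sequences. It is the usual character if $V$ has finite rank, and Harish-Chandra's character if $V$ is smooth of finite length over $K$.

(iii) The character of a family commutes with specialization. If $\Pi$ is an admissible unitary Banach representation with reduction $\overline\Pi$, then $\Pi^{\mathrm{an}}$ is nilpotent if and only if $\overline\Pi$ is. In that case $\Theta_{\Pi^{\mathrm{an}}}$ takes values in $\mathcal O$ and
$$\Theta_{\Pi^{\mathrm{an}}}\equiv\Theta_{\overline\Pi}\pmod\varpi .$$

**Theorem B.** Nilpotent representations form Serre subcategories of the admissible locally analytic and of the admissible mod $p$ representations. They include:

(i) $\Pi^{\mathrm{an}}$, and $\overline\Pi$ in the unitary case, whenever $\Pi$ is an admissible Banach representation such that $\Pi^{\mathrm{an}}$ is killed by an ideal of finite codimension in $Z(\mathfrak g)$;

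(ii) the locally analytic inductions $\mathrm{Ind}_P^G(W\otimes\pi)$, where $P\subseteq G$ is parabolic, $W$ is finite-dimensional, and $\pi$ is a smooth admissible representation of finite length of the Levi quotient.

Part (i) applies to many Hecke eigenspaces in completed cohomology [7]. Part (ii) covers all the representations of Orlik and Strauch [16].

Some hypothesis is unavoidable. Over a uniform pro-$p$ group the trivial Iwasawa module has a finite free resolution of Euler characteristic zero, so an additive character on all admissible representations of that group would give $1=0$. We do not assert that all irreducible admissible representations are nilpotent.

In Section 9 we prove a fixed point formula for principal series. In Section 10 we use families to show that, for $p\ge5$, the supersingular representations of $\mathrm{GL}_2(\mathbb Q_p)$ and their Banach lifts have character zero. Thus irreducible characters are not linearly independent. Another consequence is that the classical character of the locally algebraic part of such a lift can be read off from the quotient by that part.

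Here is an outline of the construction. The action of $g\in G^{\mathrm{reg}}$ on the dual $M$ of $V$ defines a class in the $g$-twisted Hochschild homology of an Iwasawa or distribution algebra. Choose coordinates $X_1,\dots,X_d$ for this algebra, the first $l$ of them along the centralizer of $g$. Nilpotence says that $M$ disappears when one of $X_1,\dots,X_l$ is inverted (Sections 1, 2 and 5). Regularity of $g$ implies that the twisted homology disappears when one of the other coordinates is inverted (Section 3). Hence the class comes from local cohomology with respect to all coordinates. A residue turns it into a function on the group (Section 4), and this function is the character. The congruences hold because all structure constants lie in $\mathbb Z_p$.

Several ideas have earlier sources. Hochschild classes with supports are due to Kashiwara and Schapira [12]. For microlocal and homological approaches to classical characters see [11] and [3]. Our Laurent series rings are variants of those in Schneider's appendix to [20]. Comparing a module with its reduction and exploiting symbols of central elements follows [2], [8] and, for $\mathrm{GL}_2$ and quaternion units, [19]. The lattice argument in Proposition 7.2 is modelled on Howe's [10].

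# I. Microlocalization

**Notations.** Let $G$ be an open subgroup of the group of rational points of a connected reductive matrix group over $\mathbb Q_p$, with Lie algebra $\mathfrak g$ of dimension $d$. In statements about parabolic induction or Harish-Chandra's character, $G$ is the full group of points. Groups over finite extensions of $\mathbb Q_p$ are included by restriction of scalars. Let $G_0\subset G$ be a compact open subgroup, which we may shrink at will.

We treat two cases together.

(I) The coefficient ring $A$ is complete noetherian local, with maximal ideal $\mathfrak m$ and finite residue field of characteristic $p$, and $v$ is the $\mathfrak m$-adic order. A *module* is a finitely generated $A[\![G_0]\!]$-module which is flat over $A$.

(II) $A=K$, and $v$ is the valuation with $v(\varpi)=1$. A *module* is a coadmissible $D(G_0,K)$-module.

In both cases $v(c)\ge v_p(c)$ for $c\in\mathbb Z_p$. An *admissible representation* $V$ is the dual of a module $M$ whose $G_0$-action extends to an action of $G$ by continuous $A$-linear maps. For $A=\mathbb F$, $\mathcal O$, $K$ these are the admissible smooth representations, the unit balls of admissible unitary Banach representations, and the admissible locally analytic representations.

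## 1. Laurent series

A *frame* is an ordered basis $\mathbf x=(x_1,\dots,x_d)$ of $\mathfrak g$, together with an integer $s\ge1$, such that its $\mathbb Z_p$-span $L$ consists of integral matrices divisible by $p^2$, satisfies $[L,L]\subset p^{s+1}L$, and has $H:=\exp L\subset G_0$. For any basis $\mathbf x$ and large $m$ the basis $p^m\mathbf x$ is a frame, and we may let $s\to\infty$ with $m$.

The group $H$ is uniform, with ordered basis $h_i=\exp x_i$ (cf. [6]). By the Campbell-Hausdorff formula, $\exp$ induces group isomorphisms
$$p^aL/p^{2a+s}L\simeq H^{p^a}/H^{p^{2a+s}}\qquad(a\ge0).\tag{1}$$
Put $X_i=h_i-1$ and $X^\alpha=X_1^{\alpha_1}\cdots X_d^{\alpha_d}$.

A *weight* is a vector $\nu\in\mathbb R_{>0}^d$ such that
$$\eta:=\min(1,p^s\min\nu)-2\max\nu>0 .$$
For a formal series $a=\sum_{\alpha\in\mathbb Z^d}a_\alpha X^\alpha$ over $A$ put
$$w(a)=w_\nu(a)=\inf_\alpha\,(v(a_\alpha)+\nu\cdot\alpha).$$
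We write "$a=b+\text{higher}$" if $w(a-b)>w(b)$. The binomial expansion gives
$$w(h-1)\ge\min(1,p^a\min\nu)\qquad(h\in H^{p^a}).\tag{2}$$

For a finite nonempty set $I$ of weights, let $Q(A,I)$ be the space of series with $v(a_\alpha)+\nu\cdot\alpha\to\infty$ for each $\nu\in I$. For $J\subset\{1,\dots,d\}$ let $Q_J=Q_J(A,I)$ be the subspace in which only the $X_j$ with $j\in J$ have negative exponents. We abbreviate $Q_i=Q_{\{i\}}$, and denote by $\circ$ the commutative product $X^\alpha\circ X^\beta=X^{\alpha+\beta}$.

**Lemma 1.1.** The product of $A[\![H]\!]$ extends to an algebra structure on $Q(A,I)$, with structure constants in $\mathbb Z_p$ that are independent of $A$ and $I$. Each $Q_J$ is a subalgebra, and for every $\nu\in I$
$$w(ab-a\circ b)\ge w(a)+w(b)+\eta .\tag{3}$$

*Proof.* It suffices to treat $A=\mathbb Z_p$. By (1), the coordinates of $h_jh_i$ and $h_ih_j$ with respect to $(h_1,\dots,h_d)$ agree modulo $p^s$. Hence
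$$w(X_jX_i-X_iX_j)\ge\min(1,p^s\min\nu)\ge\nu_i+\nu_j+\eta.$$
Repeatedly reordering words proves (3) on $\mathbb Z_p[\![H]\!]$.

The identity $[X_i^{p^n},a]=\sum_{j\ge1}\binom{p^n}{j}(\operatorname{ad}X_i)^j(a)X_i^{p^n-j}$ then yields
$$w([X_i^{p^n},a])\ge p^n\nu_i+w(a)+\eta_n,\qquad \eta_n:=\min_{1\le j\le p^n}\Big(j\eta+v_p\tbinom{p^n}{j}\Big)\to\infty .\tag{4}$$
So for $\gamma\in p^n\mathbb N^d$ the elements $X^\gamma a$, $aX^\gamma$ and $X^\gamma\circ a$ agree up to *relative error* $\eta_n$. By this we mean that their differences have valuation at least $\nu\cdot\gamma+w(a)+\eta_n$.

For $\alpha,\beta\in\mathbb Z^d$ define
$$X^\alpha X^\beta:=\lim_{n\to\infty}X^{-\gamma-\gamma'}\circ\big(X^{\alpha+\gamma}X^{\beta+\gamma'}\big),$$
where $\gamma,\gamma'\in p^n\mathbb N^d$ are chosen so that $\alpha+\gamma,\beta+\gamma'\ge0$. Two choices for the same $n$ agree up to relative error $\eta_n$, as one sees by comparing both with their sum. So the limit exists for every $\nu$, and its coefficients do not depend on $\nu$. Associativity and (3) pass to the limit. Choosing $\gamma,\gamma'$ supported in $J$ shows that $Q_J$ is a subalgebra. □

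Estimate (4) follows from (3), so it holds throughout $Q(A,I)$. An element which is $cX^\alpha+\text{higher}$ for each $\nu\in I$, with $c\in A^\times$ and $\alpha$ supported in $J$, is a unit of $Q_J$.

We consider three *moves* $(\mathbf x,\nu)\to(\mathbf x',\nu')$ between frames with weights:

(a) multiply some of the $x_i$, and the corresponding $\nu_i$, by $p$;

(b) permute the indices, or multiply some $x_i$ by a unit of $\mathbb Z_p$;

(c) replace $x_i$ by $x_i+cx_j$, where $c\in\mathbb Z_p$ and $\nu_j>\nu_i$.

**Lemma 1.2 (change of frame).** For each move, $A[\![H']\!]\to A[\![H]\!]$ extends to compatible isometric algebra maps $Q'_J\to Q_J$, with $J$ permuted in case (b). Moreover $Q_J=\bigoplus_{h\in H/H'}hQ'_J$.

*Proof.* Up to the permutation, $X_i'$ is a unit multiple of $X_i$ or of $X_i^p$, plus higher terms. Send $X'^\alpha$ to the corresponding product in $Q$. These products have distinct leading monomials, and their other terms are higher by a fixed positive amount. So the map is isometric. It is multiplicative by the limit formula and by (4) applied to the $X_i'$.

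Let $\beta_i$ range over $0,\dots,p-1$ for the indices multiplied by $p$, and put $\beta_i=0$ otherwise. Every monomial of $Q_J$ is the leading monomial of exactly one $X^\beta X'^\alpha$. Hence these products form an orthogonal basis. Finally, the $X^\beta$ have the same span as the coset representatives $\prod h_i^{\beta_i}$. □

We write $\mathrm{pr}:Q_J\to Q'_J$ for the projection onto the trivial coset. It is equivariant for $H'$ on both sides.

## 2. Vanishing of microlocalizations

For small rational $\mu>0$ the algebra $D_\mu=Q_\emptyset(K,(\mu,\dots,\mu))$ is one of the completions $D_r(H,K)$ of Schneider and Teitelbaum. Put
$$\Lambda_\mu=\Big\{\sum_{\alpha\in\mathbb N^d}a_\alpha X^\alpha;\ v(a_\alpha)+\mu|\alpha|\ge0\Big\},\qquad\Lambda_0=\mathcal O[\![H]\!].$$

We use the following facts from [18], Sections 3-5, 7 and 8.

- $D_\mu$ is independent of the ordered basis, is noetherian of finite global dimension, and is flat over $D(H,K)$.
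- $D(H,K)$ is flat over $\Lambda_0$, and $\Lambda_\mu[1/p]$ is flat over $D_\mu$ (Lemma 4.8 there).
- For an admissible Banach representation $\Pi$, the dual of $\Pi^{\mathrm{an}}$ is $D(H,K)\otimes_{\Lambda_0}\Pi'$.

In the next two lemmata $\Lambda$ is either $\mathbb F[\![H]\!]$, with $A=\mathbb F$, or $\Lambda_\mu$ with $0\le\mu<\min\nu$, with $A=K$. We filter $\Lambda$ by $w_\nu$. It is complete, and $w_\nu$ takes only finitely many values below any bound. The ring $\operatorname{gr}\Lambda$ is the $\mathbb F$-algebra of a finitely generated commutative monoid. Let $N$ be a finitely generated $\Lambda$-module, filtered as a quotient of a finite free module.

**Lemma 2.1.** Suppose that the symbol of $a\in\Lambda$ kills $\operatorname{gr}N$. Then $N$ has a resolution $(F,\partial)$ by finite free modules with shifted filtrations, and there are maps $h:F_j\to F_{j+1}$, such that in each degree the matrix of $\partial h+h\partial$ is $a\cdot1+\text{higher}$. This holds for left and for right modules.

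*Proof.* Lift a graded free resolution of $\operatorname{gr}N$ by successive approximation. Multiplication by the symbol of $a$ is null-homotopic on the graded resolution. Lift a homotopy. □

**Lemma 2.2.** The following are equivalent:

(i) $Q_i\otimes_\Lambda N=0$;

(ii) some $cX_i^n\in\Lambda$ with $c\in A^\times$ kills $\operatorname{gr}N$;

(iii) $\operatorname{Tor}^\Lambda_*(Q_i,N)=0$.

The equivalence of (i) and (iii) also holds for coadmissible modules over $D(H,K)$. In both settings, condition (i) passes to submodules, quotients and extensions.

*Proof.* Assume (i), and let $\rho$ be a matrix of relations for $N$. Then $q\rho=1+\text{higher}$ for a matrix $q$ of Laurent polynomials in $Q_i$. For a large $p$-power $n$ and suitable $c$, the matrix $q_0=cX_i^n\circ q$ has entries in $\Lambda$. By (4), $q_0\rho=cX_i^n\cdot 1+\text{higher}$, which proves (ii).

If (ii) holds, the null-homotopic chain map of Lemma 2.1 becomes invertible over $Q_i$. This gives (iii), which contains (i).

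For a coadmissible $M$, apply this to a $\Lambda_\mu$-lattice in $\Lambda_\mu[1/p]\otimes M$ and use flatness. Condition (i) clearly passes to quotients and extensions. It passes to submodules by (iii) and the long exact sequence. □

**Lemma 2.3 (openness).** Let $F$ be a bounded complex of finitely generated projective modules over $R$. Here $R=A[\![H]\!]$ in case (I), and $R=Q_\emptyset(K,\mu)$ for a weight $\mu$ with all $\mu_j<\nu_j$ in case (II).

(i) If $Q_i(A,\nu)\otimes F$ is acyclic, so is $Q_i(A,I)\otimes F$ for every finite set $I$ in a suitable neighbourhood of $\nu$.

(ii) In case (I), suppose that $Q_i(A/\mathfrak m,\nu)\otimes F$ is acyclic. Then $Q_i(A,t\nu')\otimes F$ is acyclic for all $\nu'$ near $\nu$ and all small $t>0$, uniformly in $\nu'$.

*Proof.* (i) The complex is contractible. Approximate a contraction by a map $h$ given by Laurent polynomials. Then the matrix entries $a$ of $1-\partial h-h\partial$ satisfy $w_\nu(a)>0$. They converge for all weights near $\nu$, so $w_{\nu'}(a)$ is locally a minimum of finitely many affine functions of $\nu'$. Thus the inequalities persist near $\nu$, and $\partial h+h\partial$ is invertible over $Q_i(A,I)$.

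(ii) Choose $h$ in this way modulo $\mathfrak m$ and lift it to $A$. For $\nu'$ near $\nu$, the terms of $a$ with unit coefficient have positive valuation for $t\nu'$. The other terms have valuation at least $1-t+t\,w_{\nu'}(a)$, which is positive for small $t$. □

**Lemma 2.4 (reduction).** Let $M_0$ be a finitely generated, $\mathcal O$-flat $\mathcal O[\![H]\!]$-module. If $Q_i(K,t\nu)\otimes M_0=0$ for arbitrarily small $t>0$, then $Q_i(\mathbb F,\nu)\otimes M_0/\varpi=0$.

*Proof.* Write $M_0=F_0/N$ with $F_0$ finite free. By flatness $\overline N=N/\varpi N$ embeds in $F_0/\varpi$. Choose finitely many $n_j\in N$ such that the symbols of their reductions $\bar n_j$ generate $\operatorname{gr}\overline N$. For $w=w_{t\nu}$ with $t$ small, $n_j$ has the same symbol as $\bar n_j$.

Given $n\in N$, write $\bar n=\sum\bar a_j\bar n_j$ with $w(\bar a_j\bar n_j)\ge w(\bar n)\ge w(n)$. Lift the $\bar a_j$ without changing their valuations. Then $n-\sum a_jn_j$ lies in $\varpi N$ and has valuation at least $w(n)$. Iterating shows that the symbols of the $n_j$ generate $\operatorname{gr}N$. Therefore
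$$\operatorname{gr}M_0=\operatorname{gr}\mathcal O\otimes_{\mathbb F}\operatorname{gr}(M_0/\varpi),$$
and we conclude by Lemma 2.2. □

# II. Traces

**Notations.** Fix $g\in G^{\mathrm{reg}}$, with connected centralizer $T$. Write $\mathfrak g=\mathfrak t\oplus\mathfrak q$, where $\mathfrak q=[\mathfrak t,\mathfrak g]$, and put $l=\dim\mathfrak t$. The map $\operatorname{Ad}g-1$ is invertible on $\mathfrak q$. A basis is *adapted* if $x_1,\dots,x_l\in\mathfrak t$ and $x_{l+1},\dots,x_d\in\mathfrak q$. From now on frames are adapted, and moves respect the two blocks.

We write $H_j(U,-)=\operatorname{Tor}_j^{\mathbb Z_p[\![U]\!]}(\mathbb Z_p,-)$, also for complexes. Since $\det\operatorname{Ad}=1$, the open subgroups $U\subset H$ are orientable Poincaré duality groups of dimension $d$ ([14], V.2.5.8). After a choice of orientation, $H_d(U,Y)=Y^U$, and transfer maps become inclusions of invariants.

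## 3. Twisted conjugation

The group $U=H\cap g^{-1}Hg$ acts on any complete bimodule $Y$ by
$$u\cdot y=(gug^{-1})\,y\,u^{-1}.$$
Put $H^g_*(Y)=H_*(U,Y)$.

Let $k\ge0$ be minimal such that both maps $p^k(\operatorname{Ad}g-1)^{\pm1}$ preserve $L\cap\mathfrak q$. This number does not change when $\mathbf x$ is replaced by $p^m\mathbf x$. We call $\nu$ *good* if
$$p^{2k+2}\max\nu<\min(1,p^s\min\nu).$$

**Lemma 3.1.** Let $\nu$ be good, and let $I$ be a finite set of weights sufficiently close to $\nu$. If $J$ contains an index $j>l$, then $H^g_*(Q_J(A,I))=0$.

*Proof.* Put $y_i=p^kx_i$ for $i\le l$, and $y_i=p^k(\operatorname{Ad}g-1)^{-1}x_i$ for $i>l$. The lattice they span lies between $p^{2k}L$ and $L\cap\operatorname{Ad}(g)^{-1}L$. So $\mathbf y$ is a frame with parameter $s-2k$, its group $U_0$ lies in $U$, and $p^k\nu$ is a weight for it. Put $u_i=\exp y_i$ and $Y_i=u_i-1$.

For $b\in Q_J$ we have $u_i\cdot b=(gu_ig^{-1}u_i^{-1})(u_ibu_i^{-1})$. By (3),
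$$w(u_ibu_i^{-1}-b)\ge w(b)+\eta,\qquad\eta>p^k\max\nu.$$
The commutator $gu_ig^{-1}u_i^{-1}$ is trivial for $i\le l$. By (1) it lies in $h_i^{p^k}H^{p^s}$ for $i>l$. Consequently each $Y_i$ raises $w$ by at least $p^k\nu_i$, and
$$w(\lambda\cdot b)\ge w_{p^k\nu}(\lambda)+w(b)\qquad(\lambda\in\mathbb Z_p[\![U_0]\!]).$$
Moreover $Y_j$ acts as left multiplication by $X_j^{p^k}$, up to an operator of strictly higher valuation. It is therefore bijective on $Q_J$, and its inverse lowers $w$ by $p^k\nu_j$.

Apply Lemma 2.1 to the trivial right $\mathbb Z_p[\![U_0]\!]$-module, with $a=Y_j$. The strict inequalities involved persist near $\nu$. So $\partial h+h\partial$ is bijective on $F\otimes Q_J(A,I)$ in degrees at most $d+1$, and $H_*(U_0,Q_J)=0$. Since $U_0$ is subnormal in the pro-$p$ group $U$, the Hochschild-Serre spectral sequence finishes the proof. □

## 4. The trace attached to a frame

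Let $M$ be a module. An *operator over $g$* is a continuous $A$-linear map $\varphi:M\to M$ with $\varphi(um)=gug^{-1}\varphi(m)$ for $u\in G_0\cap g^{-1}G_0g$. Fix a frame and a good weight $\nu$.

In case (I) put $R=A[\![H]\!]$ and $M_R=M$. In case (II) let $R=Q_\emptyset(K,\mu)$ for a weight $\mu$ with all $\mu_j<\nu_j$, and put $M_R=R\otimes_{D(H,K)}M$. We require $R$ to be noetherian and flat over $D(H,K)$, and $M_R$ to have finite projective dimension. We call $R$ a *level*. The algebras $D_\mu$ with $\mu$ small are levels, and every level receives a map from one of them.

Choose a finite resolution $F\to M_R$ by finitely generated projective $R$-modules. In case (I) it exists because $M$ is $A$-flat and $(A/\mathfrak m)[\![H]\!]$ has finite global dimension. Put $F^\vee=\operatorname{Hom}_R(F,R)$. We call $(\mathbf x,\nu)$ *suitable* for $M$ if $Q_i\otimes_RF$ is acyclic for all $i\le l$, and we assume this throughout the section.

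**Lemma 4.1.** Let $N$ be a finitely generated $R$-module. Let $H$ act on $N\widehat\otimes_AF^\vee$ by $h(n\otimes f)=hn\otimes fh^{-1}$. The map $n\otimes f\mapsto(m\mapsto f(m)n)$ identifies $H_*(H,N\widehat\otimes F^\vee)$ with the homology of $\operatorname{Hom}_R(F,N)$.

*Proof.* It suffices to treat $F=R$. The coproduct and the antipode of $R$ are continuous, so $n\otimes h\mapsto hn\otimes h$ extends to an automorphism of $N\widehat\otimes R$. After applying it, $H$ acts on the second factor only. Now $H_*(H,R)=A$ in degree zero, by flatness of $R$ over the Iwasawa algebra. The complex computing this homology is topologically split over $A$, so we may apply $N\widehat\otimes-$. □

In particular the identity of $M_R$ defines a class $[\mathrm{id}]\in H_0(H,M_R\widehat\otimes F^\vee)$. Transfer it to $U$ and apply $\varphi\otimes1$. This gives
$$[\varphi]\in H_0^g(M_R\widehat\otimes F^\vee)=H_0^g(F\widehat\otimes F^\vee).$$

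In case (II), $\varphi$ need not act on $M_R$, and we proceed as follows. By continuity $\varphi$ extends to a map $M_{\tilde R}\to M_R$ for some level $\tilde R\to R$. Take a resolution $\tilde F$ over $\tilde R$, and take $F=R\otimes\tilde F$, which is a resolution by flatness over $D(H,K)$. Start from $[\mathrm{id}]$ over $\tilde R$, and use the natural map $\tilde F^\vee\to F^\vee$ in place of $1$.

Let $\check C=\bigoplus_JQ_J[-|J|]$ be the Čech complex, and let $\check C_T$ be its quotient formed by the $J\subset\{1,\dots,l\}$. We have maps of complexes of $R$-bimodules
$$\check C\to\check C_T\to Q_\emptyset.$$
Looking at one monomial at a time shows that $\check C$ is quasi-isomorphic to $B[-d]$. Here $B$ is the quotient of $Q$ represented by the series in which all exponents are negative.

The terms of $F\widehat\otimes F^\vee$ are finitely generated projective modules over $R^e=R\widehat\otimes R^{\mathrm{op}}$. If $J$ contains an index $i\le l$, then
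$$\operatorname{Hom}_{R^e}(F\widehat\otimes F^\vee,Q_J)=\operatorname{Hom}_R(F,Q_J\otimes_RF)$$
is acyclic. Hence the evaluation map $F\widehat\otimes F^\vee\to R\to Q_\emptyset$ lifts to a chain map $\widetilde{\mathrm{ev}}$ into $\check C_T$, uniquely up to homotopy. Together with Lemma 3.1 this gives
$$H_0^g(F\widehat\otimes F^\vee)\xrightarrow{\ \widetilde{\mathrm{ev}}\ }H^g_0(\check C_T)\xleftarrow{\ \sim\ }H^g_0(\check C)=H_d^g(B)=B^U .$$
We denote the image of $[\varphi]$ by $\theta(\varphi)\in B^U$.

**Lemma 4.2.** (i) $\theta(\varphi)$ does not depend on $R$ or $F$.

(ii) It is linear in $\varphi$, and additive for short exact sequences of modules that are preserved by $\varphi$ and for which $(\mathbf x,\nu)$ is suitable. On a finite direct sum only the diagonal blocks of $\varphi$ contribute.

(iii) It commutes with local homomorphisms $A\to A'$ in case (I), and with the passage from a module $M_0$ over $\mathcal O$ to $D(H,K)\otimes M_0$.

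(iv) As a formal series it is locally constant in $\nu$.

(v) For a move between good suitable pairs, $\theta'(\varphi)=\mathrm{pr}\,\theta(\varphi)$.

*Proof.* For (i) and (iii), base change preserves the resolution, the class $[\mathrm{id}]$ and the evaluation map, and it induces a map of Čech complexes. It preserves $\widetilde{\mathrm{ev}}$ by uniqueness.

(ii) Linearity is clear. For $0\to M_1\to M\to M_2\to0$ choose a termwise split sequence of resolutions $0\to F_1\to F\to F_2\to0$. Let $\mathcal E$ be the kernel of $F\widehat\otimes F^\vee\to F_2\widehat\otimes F_1^\vee$. Under Lemma 4.1 it corresponds to the complex of endomorphisms of $F$ preserving $F_1$. So the identity defines a class in $H_0(H,\mathcal E)$.

The complex $\mathcal E$ is quasi-isomorphic to the kernel of $M_R\widehat\otimes F^\vee\to M_{2,R}\widehat\otimes F_1^\vee$, and $\varphi$ respects these kernels. We obtain a class in $H_0^g(\mathcal E)$ that maps to $[\varphi]$. Under
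$$\mathcal E\to(F_1\widehat\otimes F_1^\vee)\oplus(F_2\widehat\otimes F_2^\vee)$$
it maps to $([\varphi_1],[\varphi_2])$. On $\mathcal E$ the evaluation map is the sum of the two evaluation maps. Its lift to $\check C_T$ is again unique up to homotopy, since $\mathcal E$ is an extension of complexes $F_a\widehat\otimes F_b^\vee$. Additivity follows. On a direct sum, write $\varphi$ as a sum of triangular operators.

(iv) For $\nu'$ near $\nu$, Lemmata 2.3 and 3.1 allow the construction with $I=\{\nu,\nu'\}$. The result maps to the series for $\nu$ and to the series for $\nu'$.

(v) In case (II) take $R=D_\mu$. Let $R'\subset R$ be the closed subalgebra generated by $H'$. Then $R=\bigoplus_{h\in H/H'}hR'$, so $R'$ is a level for $H'$ and $F$ is a resolution over it. The map $\mathrm{pr}$ identifies $F^\vee$ with $\operatorname{Hom}_{R'}(F,R')$, and we may take $\widetilde{\mathrm{ev}}{}'=\mathrm{pr}\circ\widetilde{\mathrm{ev}}$. Finally, the identity
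$$\sum_{h\in H'\backslash H}\mathrm{pr}(ah^{-1})h=a\qquad(a\in R)$$
shows that $[\mathrm{id}]$ for $H$ transfers to $[\mathrm{id}]$ for $H'$. □

**Lemma 4.3 (residue).** There is a canonical $A$-linear form $\tau:B\to A$, given by $\tau(\sum a_\alpha X^\alpha)=\sum a_\alpha\tau_\alpha$ with constants $\tau_\alpha\in\mathbb Z_p$ independent of $A$ and $\nu$, such that:

(i) $\tau(hb)=\tau(bh)$ for $h\in H$;

(ii) $\tau'\circ\mathrm{pr}=\tau$ for every move;

(iii) $\tau(\theta(\varphi))=\operatorname{tr}\varphi$ if $A$ is finite and $M$ is free of finite rank over $A$.

*Proof.* Suppose first that $A$ is finite. Then $B$ is the free $A$-module on the monomials with negative exponents, and the left action of $H$ on it is smooth.

Let $N$ be a module which is finite free over $A$, with resolution $F$. By Lemmata 2.2 and 2.3(ii), $Q_i\otimes F$ is acyclic for *every* $i$. Here we use that, for finite $A$, the rings $Q_J$ do not change when $\nu$ is rescaled. So evaluation lifts all the way to $\check C$.

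By Poincaré duality $F^\vee$ is quasi-isomorphic to $N^\natural[-d]$, where $N^\natural=\operatorname{Ext}^d_R(N,R)$ is finite free over $A$. The lift induces a bimodule map
$$\kappa:N\otimes N^\natural\to B.$$
The adjoint of the lift is a section of the quasi-isomorphism $\operatorname{Hom}_R(F,\check C)\to F^\vee$. Thus $\kappa$ identifies $N^\natural$ with $\operatorname{Hom}_R(N,B)$.

For a second such module $N_1$, Lemma 4.1 gives a natural isomorphism
$$(N_1\otimes N^\natural)^H\simeq\operatorname{Hom}_H(N,N_1).$$
By Yoneda's lemma, $[\mathrm{id}]\in N\otimes N^\natural$ is the canonical tensor of a perfect pairing $\langle\ ,\ \rangle$. This pairing is natural in $N$ and satisfies $\langle hn,f\rangle=\langle n,fh\rangle$.

Every element of $B$ has the form $\kappa(1\otimes f)$ with $N=A[H/H^{p^m}]$ for some $m$. By naturality there is therefore a unique linear form $\tau$ with
$$\tau(\kappa(n\otimes f))=\langle n,f\rangle\qquad\text{for all }N,n,f.$$
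Property (i) is immediate, and (iii) follows from $\theta(\varphi)=\kappa((\varphi\otimes1)[\mathrm{id}])$.

The proof of Lemma 4.2 shows that $\kappa$ and $[\mathrm{id}]$ are compatible with moves and with change of $A$. Hence so is $\tau$. Taking $A=\mathbb Z/p^n$ for all $n$ defines the $\tau_\alpha$. Properties (i) and (ii) then hold for monomials over $\mathbb Z_p$, and in general by continuity. □

Changing the orientation multiplies $\theta$ by a unit and $\tau$ by its inverse. So $\tau(\theta(\varphi))$ does not depend on it.

## 5. Nilpotent modules

For each Cartan subalgebra $\mathfrak t$, fix a norm on $\mathfrak g$ for which $\mathfrak t$ and $\mathfrak q$ are orthogonal. Let $(x_j^*)$ be the dual basis of an adapted basis $\mathbf x$. We call $\nu$ *$C$-steep* if
$$\nu_j>C\,|x_i|\,|x_j^*|\,\nu_i\qquad(i\le l<j).$$

**Definition 5.1.** A module $M$ over $A=K$, or over a finite field, is *nilpotent* if for every Cartan subalgebra $\mathfrak t$ there is a constant $C$ with the following property. For every adapted frame and every compact set $\Omega$ of $C$-steep weights there is $t_0>0$ such that
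$$Q_i(A,t\nu)\otimes M=0\qquad(i\le l,\ \nu\in\Omega,\ 0<t\le t_0).$$
A general module in case (I) is nilpotent if $M/\mathfrak mM$ is. A representation is nilpotent if its dual module is.

Informally, a steep weight describes a polydisc in $\mathfrak g^*$ that is long in the directions of $\mathfrak t^*$. The definition asks the support of $M$ to avoid its far faces, as the nilpotent cone does.

**Lemma 5.2.** (i) Over $K$ and over $\mathbb F$ the nilpotent modules form a Serre subcategory.

(ii) A module $M_0$ over $\mathcal O$ is nilpotent if and only if $D(G_0,K)\otimes M_0$ is.

(iii) If $M$ is nilpotent and $\Omega$ is a compact set of good $C$-steep weights, then $(\mathbf x,t\nu)$ is suitable for all $\nu\in\Omega$ and all small $t$.

*Proof.* Part (i) is Lemma 2.2. Part (ii) follows from Lemma 2.4 in one direction, and from Lemma 2.3(ii) and compactness in the other. Part (iii) follows from Lemma 2.2 in case (II), and from Lemmata 2.2 and 2.3(ii) in case (I). □

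**Theorem 5.3.** Let $\varphi$ be an operator over $g$ on a nilpotent module $M$. For an adapted frame, a good $C$-steep weight $\nu$ and sufficiently small $t$, compute
$$\operatorname{Tr}(\varphi|M):=\tau(\theta(\varphi))\in A$$
with the weight $t\nu$. The result does not depend on these choices. It is linear, additive and compatible with change of coefficients, in the sense of Lemma 4.2. If $M$ is free of finite rank over $A$, it is the usual trace.

*Proof.* For a fixed frame the good steep weights form a convex set, stable under multiplication by $0<t\le1$. Apply Lemma 5.2(iii) to a segment in this set, and then Lemma 4.2(iv). This shows that the value is independent of $\nu$ and of small $t$.

Moves of type (a) preserve steepness. So Lemmata 4.2(v) and 4.3(ii) show that $\mathbf x$ and $p\mathbf x$ give the same value. We thus obtain a value for every adapted basis $\mathbf x$, by using $p^m\mathbf x$ with $m$ large.

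Suppose two adapted bases differ as in a move. Choose vectors $\nu,\nu'$ that are related as the move requires and are steep for the respective bases. This is possible by taking the first $l$ entries very small. Since $k$ stays fixed while $s\to\infty$, small multiples of $\nu,\nu'$ are good for $p^m\mathbf x,p^m\mathbf x'$ when $m$ is large. The same two lemmata show that the values agree. Moves and their inverses connect any two adapted bases, so the value is well defined.

The formal properties follow from Lemma 4.2. For modules of finite rank, reduce modulo $\mathfrak m^n$ and use Lemma 4.3(iii). If $A=K$, first choose a lattice and rescale $\varphi$ to preserve it. □

# III. Characters of admissible representations

## 6. Definition and regularity of characters

**Definition 6.1.** Let $V$ be a nilpotent admissible representation with dual module $M$. Its *character* is
$$\Theta_V(g)=\operatorname{Tr}(g^{-1}|M)\qquad(g\in G^{\mathrm{reg}}).$$

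Since the trace involves no choices, transport of structure shows that $\Theta_V$ is invariant under conjugation by $G$.

**Theorem 6.2.** The function $\Theta_V$ is continuous in case (I) and locally analytic in case (II). If in case (II) the centre $Z(\mathfrak g)$ acts on $V$ through $\chi$, then it acts on $\Theta_V$, by right differentiation, through $\chi$.

*Proof.* Fix $g$, and a frame and weight that compute $\operatorname{Tr}(g|M)$. Put $\theta=\theta(g)$ and
$$f(h)=\tau(h^{-1}\theta)\qquad(h\in H).$$
The Mahler coefficients of $h\mapsto\tau(h\theta)$ are the elements $\tau(X^\beta\theta)$. We have $v(\tau(b))\ge w(b)$ on $B$, because all exponents are negative. Hence
$$v(\tau(X^\beta\theta))\ge\nu\cdot\beta+w(\theta).$$
So $f$ is continuous. In case (II) it is locally analytic, by Amice's criterion ([14], III.1.3.9).

Let $z\in T\cap H$ be close to $1$. The element $z^{-1}g$ has the same $\mathfrak t$, $k$ and $U$ as $g$, so the same frame and weight compute its trace. Left multiplication by $z^{-1}$ intertwines the two twisted actions of $U$ and carries $[g]$ to $[z^{-1}g]$. Therefore $\theta(z^{-1}g)=z^{-1}\theta$, that is,
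$$\Theta_V(g^{-1}z)=f(z).$$

Since $\theta\in B^U$, Lemma 4.3(i) shows that $x\mapsto f(gx)$ is invariant under conjugation by $U$ on $g^{-1}H$. The map $(u,z)\mapsto ug^{-1}zu^{-1}$ is submersive at $(1,1)$. Hence $\Theta_V(x)=f(gx)$ for all $x$ near $g^{-1}$, which proves the first assertion.

Finally, $\zeta\in Z(\mathfrak g)$ is central in $R$, so $\theta(\zeta g)=\zeta\theta$. Thus $f$ is an eigenfunction for left differentiation, with the infinitesimal character of $M$. The antipode exchanges left and right differentiation by central elements, and it also exchanges the infinitesimal characters of $M$ and $V$. □

Together with Lemma 5.2 and Theorem 5.3 this proves Theorem A, except for the comparison with Harish-Chandra's character, which is made in Section 8.

## 7. Criteria for nilpotence

The two propositions of this section, with Lemma 5.2, prove Theorem B.

**Proposition 7.1.** Let $\Pi$ be an admissible Banach representation such that $\Pi^{\mathrm{an}}$ is killed by an ideal of finite codimension in $Z(\mathfrak g)$. Then $\Pi^{\mathrm{an}}$ is nilpotent.

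*Proof.* Let $M_0\subset\Pi'$ be a finitely generated $\mathcal O[\![G_0]\!]$-lattice, and let $M$ be the dual of $\Pi^{\mathrm{an}}$. Let $\mathfrak a$ be the annihilator of $M$ in $U(\mathfrak g_K)$.

The zero set of $\operatorname{gr}\mathfrak a$ lies in the nilpotent cone, which meets $\mathfrak q^\perp$ only in $0$. So $S(\mathfrak g_K)/\operatorname{gr}\mathfrak a$ is a finite graded $S(\mathfrak q_K)$-module. Write the action of $x\in\mathfrak t$ on homogeneous generators as a matrix depending linearly on $x$. Its characteristic polynomial gives
$$x^n+a_1(x)x^{n-1}+\dots+a_n(x)\in\operatorname{gr}\mathfrak a,$$
where $a_m:\mathfrak t\to S^m(\mathfrak q_K)$ is a homogeneous polynomial map of degree $m$.

Fix a frame, a $C$-steep weight $\nu$ and an index $i\le l$. Put $e=v(p)$ and $w=w_{t\nu}$. Below, $O(1)$ is bounded independently of the frame, $\nu$, $t$ and $C$. From $x_j=\log(1+X_j)$ we get
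$$w(x_j)=\min_{r\ge0}(p^rt\nu_j-re)=e\log_p(t\nu_j)+O(1).$$
Steepness therefore gives $w(y)\ge e\log_p(C|x_i|t\nu_i)-O(1)$ for $y$ in a fixed basis of $\mathfrak q$. Lift $a_m(x_i)$ to $U(\mathfrak g_K)$ using ordered monomials in that basis. Then
$$w(a_m(x_i))\ge m\,w(x_i)+me\log_pC-O(1).$$
Choose $C$ so large that the right-hand side exceeds $m\,w(x_i)$ for $1\le m\le n$.

Lift the displayed relation, for $x=x_i$, to an element $u\in\mathfrak a$. Its terms of order less than $n$ have valuation at least $(n-1)e\log_pt$ minus a constant. Hence $u=x_i^n+\text{higher}$ for small $t$.

For $t$ outside a sequence tending to $0$, the minimum defining $w(x_i)$ is attained only once. Then $x_i=cX_i^{p^r}+\text{higher}$, and $u$ is a unit of $Q_i(K,t\nu)$. Since $u$ kills $M$, we get $Q_i(K,t\nu)\otimes M=0$ for arbitrarily small $t$. By Lemma 2.4, $M_0/\varpi$ is nilpotent. By Lemma 5.2(ii), so is $M$. □

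**Proposition 7.2.** Let $P=EN$ be a parabolic subgroup with Levi factor $E$, where $P=G$ is allowed. Let $W$ be a finite-dimensional locally analytic representation of $P$, and let $\pi$ be a smooth admissible representation of $E$ of finite length. Then $V=\mathrm{Ind}_P^G(W\otimes\pi)$ is nilpotent.

*Proof.* For admissibility see [16]. The group $N$ acts unipotently on $W$, so by dévissage we may assume that it acts trivially. Choose a small subgroup $E_0=\exp L_0$ of $E$, with $L_0\subset\operatorname{Lie}E$ a lattice, such that $E_0$ acts trivially modulo $\varpi$ on a lattice in $W$ and the contragredient $\tilde\pi$ is generated by $\tilde\pi^{E_0}$.

For $y\in G$ and $\tilde v\in\tilde\pi^{E_0}$, the functionals $f\mapsto\langle\ell\otimes\tilde v,f(y)\rangle$, with $\ell\in W'$, form a finite-dimensional subspace $M_{y,\tilde v}$ of $M=V'$. These functionals separate the points of $V$. So they span a dense subspace of $M$, and they generate each $M_R$. If $u\in yE_0Ny^{-1}$, then $M_{y,\tilde v}$ is killed by a polynomial in $u$ over $\mathcal O$ that is congruent to $(u-1)^{\dim W}$ modulo $\varpi$.

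Choose $C$ such that the closed cone
$$\Gamma=\{\xi\in\mathfrak g^*;\ |\xi|_{\mathfrak q}|\le|\xi|/C\}$$
contains no nonzero nilpotent element. Fix a frame, a compact set $\Omega$ of $C$-steep weights, and $i\le l$. It suffices to prove the following claim.

(+) There is an integer $b$ such that, for all $y\in G$ and $\nu\in\Omega$, some $u\in H\cap yE_0Ny^{-1}$ satisfies $u-1=X_i^{p^b}+\text{higher}$ for $w_{t\nu}$ whenever $p^bt\nu_i<1$.

Indeed, once $p^bt\nu_i\dim W<1$, the above polynomial in $u$ is a unit of $Q_i(K,t\nu)$. Then all our generators vanish in $Q_i\otimes M$.

To prove (+), let $a_j$ be the least integer with $p^{a_j}\nu_j>p^b\nu_i$. Take $b$ large enough that $a_j\ge0$ throughout $\Omega$. We show that, for large $b$,
$$p^bx_i\in\operatorname{Ad}(y)(L_0+\mathfrak n)+\sum_jp^{a_j}\mathbb Z_px_j .\tag{5}$$

If (5) fails, there is $\xi\in\mathfrak g^*$ which is integral on the right-hand side and has $|\xi(x_i)|\ge p^{b+1}$. For $j>l$ we obtain
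$$|\xi(x_j)|\,|x_j^*|\le p^{b+1}\frac{\nu_i}{\nu_j}|x_j^*|\le\frac{|\xi(x_i)|}{C|x_i|}\le\frac{|\xi|}C .$$
So $\xi\in\Gamma$, and $|\xi|\ge p^{b+1}/|x_i|$.

On the other hand, a conjugate of $\xi$ vanishes on $\mathfrak n$ and is integral on $L_0$. On $\mathfrak n^\perp$ the invariant polynomials depend only on the restriction to $\operatorname{Lie}E$. Hence the basic invariants of $\xi$ are bounded, independently of $y$, $\nu$ and $b$. By homogeneity and the choice of $\Gamma$, this bounds $|\xi|$. For large $b$ we have a contradiction.

By (5) there is an element $u=\exp(\sum c_jx_j)$ of $H\cap yE_0Ny^{-1}$ with $c_i\equiv p^b\pmod{p^{b+1}}$ and $c_j\in p^{a_j}\mathbb Z_p$ for $j\ne i$. Put $a=\min_jv_p(c_j)$. By (1), $u\in\prod h_j^{c_j}\cdot H^{p^{a+s}}$. Moreover
$$p^{a+s}\min\nu>p^a\max\nu\ge p^b\nu_i.$$
Now (+) follows from (2) and the binomial expansion of each $h_j^{c_j}$. □

## 8. The smooth case

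Let $\pi$ be an admissible smooth representation of $G_0$ over $K$, and let $W$ be finite-dimensional. Suppose that $M=(\pi\otimes W)'$ is nilpotent. Let $\psi$ and $\psi_W$ be endomorphisms of $\pi$ and $W$ whose transposes are operators over a regular element, and let $\varphi$ be the transpose of $\psi\otimes\psi_W$. Fix a frame and a weight that compute $\operatorname{Tr}(\varphi|M)$. Let $e_m$ be the projector of $\pi$ onto its $H^{p^m}$-invariants.

**Lemma 8.1.** For all large $m$,
$$\operatorname{Tr}(\varphi|M)=\operatorname{tr}(e_m\psi e_m)\operatorname{tr}(\psi_W).$$

*Proof.* Fix a level $R=D_\mu$. For large $m$ and $h=\exp x\in H^{p^m}$, the series $\sum x^n/n!$ converges to $h$, both in $R$ ([5], Remark 7.3) and in $\operatorname{End}W$.

Let $\rho$ be an irreducible $H$-summand of $\pi$. On $(\rho\otimes W)'$ this series acts as $1\otimes h$, whereas $h$ acts as $h\otimes h$. So the map $(\rho\otimes W)'\to M_R$ factors through the $H^{p^m}$-coinvariants of $\rho'$. It is zero unless $\rho\subset e_m\pi$.

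Write $M=M_1\oplus M_2$, with $M_1=(e_m\pi\otimes W)'$. By density, $M_{2,R}=0$. Lemma 4.2(ii) shows that only the block of $\varphi$ on $M_1$ contributes. The same frame and weight compute the trace of this block, because suitability passes to direct summands. Since $M_1$ is finite-dimensional, this is the usual trace. □

**Theorem 8.2.** Let $\pi$ be a smooth admissible representation of $G$ of finite length, with Harish-Chandra character $\theta_\pi$. Let $W$ be a finite-dimensional locally analytic representation of $G$. Then
$$\Theta_{\pi\otimes W}(g)=\theta_\pi(g)\operatorname{tr}(g|W).$$

*Proof.* The representation is nilpotent by Proposition 7.2. The number $\operatorname{tr}(e_mge_m)$ is the average of $\theta_\pi$ over $gH^{p^m}$. For large $m$ it equals $\theta_\pi(g)$, by local constancy [9]. Apply Lemma 8.1. □

## 9. Principal series

Put $\varepsilon(a)=a|a|_p\in\mathbb Z_p^\times$ for $a\in\mathbb Q_p^\times$. Let $W$ be a finite-dimensional locally analytic representation of a parabolic subgroup $P$, and let $\mathcal W$ be the associated bundle on $Y=G/P$. A regular element $g$ has finitely many fixed points on $Y$, all of them nondegenerate.

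**Theorem 9.1.** For all $g\in G^{\mathrm{reg}}$,
$$\Theta_{\mathrm{Ind}_P^GW}(g)=\sum_{y\in Y,\ gy=y}\frac{\operatorname{tr}(g|\mathcal W_y)}{\varepsilon\big(\det_{\mathbb Q_p}(1-g^{-1}|T_yY)\big)} .$$
The same formula holds in $\mathbb F$ for the smooth induction of a smooth character $P\to\mathbb F^\times$.

*Proof.* **Step 1: localization.** Partition $Y$ into small compact open neighbourhoods $Y_y$ of the fixed points and compact open sets $Z$ with $gZ\cap Z=\emptyset$. Shrink $G_0$ so that it preserves every piece. Only diagonal blocks contribute to the trace, so the character is $\sum_y\ell_y(W)$, where $\ell_y(W)$ is the trace of the block belonging to $Y_y$. The same argument shows that $\ell_y(W)$ does not change when $Y_y$ is shrunk.

**Step 2: dependence on $W$.** The locally analytic sections over $Y_y$ are the locally analytic vectors in the Banach space of continuous sections. Trivialize $\mathcal W$ near $y$ and choose a lattice $W_0\subset\mathcal W_y$. The group acts by
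$$(hf)(z)=c(h,z)f(h^{-1}z),$$
with $c$ continuous and $c(1,z)=1$. For small $G_0$ the lattice $C(Y_y,W_0)$ is stable, and it is nilpotent by Lemma 5.2(ii). Rescale the block of $g$ so that it preserves this lattice.

Given $n$, shrink $Y_y$ and $G_0$ until $c(g,z)\equiv c(g,y)$ and $c(h,z)\equiv1$ modulo $\varpi^n$ for $h\in G_0$. Modulo $\varpi^n$, our block is then the tensor product of $c(g,y)$ with the block for the trivial bundle. By Theorem 5.3, and because $n$ is arbitrary,
$$\ell_y(W)=\operatorname{tr}(g|\mathcal W_y)\,\ell_y(1).$$

**Step 3: the trivial bundle.** The locally analytic de Rham complex of $Y_y$ resolves $C^\infty(Y_y,K)$, compatibly with the blocks of $g$. Put $\Delta=\det(1-g^{-1}|T_yY)$. By additivity, Step 2 and Lemma 8.1,
$$\Delta\cdot\ell_y(1)=\sum_{S}\frac{\operatorname{vol}(S\cap gS)}{\operatorname{vol}(S)}$$
for large $m$, where $S$ runs over the $H^{p^m}$-orbits in $Y_y$.

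The orbits that contribute lie within distance $O(p^{-m})$ of $y$. In a chart at $y$ they are cosets of $p^mL_y$, where $L_y$ is the image of $L$ in $T_yY$. The sum is therefore
$$\frac{\operatorname{vol}\{z;\ z-g^{-1}z\in p^mL_y\}}{\operatorname{vol}(p^mL_y)}=|\Delta|_p^{-1}.$$
Thus $\ell_y(1)=\varepsilon(\Delta)^{-1}$.

The last assertion follows by applying Theorem A(iii) to the continuous induction of the Teichmüller lift. □

**Remark 9.2.** For split groups over $\mathbb Q_p$, the local terms are those that Diepholz found for the Iwahori subgroup ([5], Theorem 13.1). For $\mathrm{SL}_2(\mathbb Q_p)$ we obtain the first two terms of [5], Theorem 12.7. The third term there is not invariant under the Weyl group, so that $\mathfrak n$-character is not the restriction of a class function.

## 10. The $p$-adic Langlands correspondence for $\mathrm{GL}_2(\mathbb Q_p)$

Let $G=\mathrm{GL}_2(\mathbb Q_p)$, and let $P$ be the upper triangular subgroup. For continuous characters $\delta_1,\delta_2$ of $\mathbb Q_p^\times$ put
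$$I(\delta_1,\delta_2)=\mathrm{Ind}_P^G(\delta_2\otimes\delta_1\varepsilon^{-1}).$$
By Theorem 9.1 its character vanishes on the elliptic elements, and
$$\Theta_{I(\delta_1,\delta_2)}\begin{pmatrix}a&\\&b\end{pmatrix}=\frac{\delta_1(a)\delta_2(b)-\delta_2(a)\delta_1(b)}{\varepsilon(a-b)} .\tag{6}$$
This expression changes sign when $\delta_1$ and $\delta_2$ are exchanged.

Let $p\ge5$. Let $\bar\rho$ be an absolutely irreducible two-dimensional representation of $\mathrm{Gal}(\overline{\mathbb Q}_p|\mathbb Q_p)$ over $\mathbb F$, with associated supersingular representation $\pi(\bar\rho)$. Let $A$ be its universal deformation ring with a fixed determinant. It is a power series ring over $\mathcal O$. We use three known results.

- There is a compact $A$-flat module $M$ with $G$-action such that $M/\mathfrak mM$ is dual to $\pi(\bar\rho)$. Its specialization at a lift $\rho$ is dual to a lattice in Colmez's Banach representation $\Pi(\rho)$. This $M$ is the projective envelope studied by Paškūnas [17].
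- The twists of crystalline lifts with distinct Hodge-Tate weights, whose Frobenius eigenvalues have ratio different from $1$ and $p^{\pm1}$, are Zariski dense in $\operatorname{Spec}A$ ([4], [13]).
- For each of these lifts, $\Pi(\rho)^{\mathrm{an}}$ is an extension of $I(\delta_2,\delta_1)$ by $I(\delta_1,\delta_2)$ for suitable $\delta_1,\delta_2$ ([15], Theorem 1.2).

**Theorem 10.1.** The representation $\pi(\bar\rho)$ is nilpotent, and so is $\Pi(\rho)^{\mathrm{an}}$ for every lift $\rho$ of $\bar\rho$. All their characters vanish identically on $G^{\mathrm{reg}}$.

*Proof.* Let $\rho_0$ belong to the dense set. By Proposition 7.2 and (6), $\Pi(\rho_0)^{\mathrm{an}}$ is nilpotent and has character zero. By Lemma 5.2(ii) its reduction $\pi(\bar\rho)$ is nilpotent.

By Nakayama's lemma $M$ is finitely generated over $A[\![G_0]\!]$. It is therefore dual to a nilpotent family, with a character $\Theta:G^{\mathrm{reg}}\to A$. Each $\Theta(g)$ vanishes on a Zariski dense set, so it is zero. Specializing at $\rho$ and at $\mathfrak m$ proves the theorem. □

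**Corollary 10.2.** Suppose that $\Pi(\rho)^{\mathrm{an}}$ contains a locally algebraic representation $\pi\otimes W$, with $\pi$ smooth of finite length and $W$ algebraic. Then for all $g\in G^{\mathrm{reg}}$,
$$\Theta_{\Pi(\rho)^{\mathrm{an}}/(\pi\otimes W)}(g)=-\theta_\pi(g)\operatorname{tr}(g|W).$$

*Proof.* Combine Theorems 8.2 and 10.1 with additivity. □

## References

[1] Ardakov, K., Wadsley, S.: $K_0$ and the dimension filtration for $p$-torsion Iwasawa modules, *Proc. London Math. Soc. 97*, 2008

[2] Ardakov, K., Wadsley, S.: On irreducible representations of compact $p$-adic analytic groups, *Ann. of Math. 178*, 2013

[3] Bezrukavnikov, R., Kazhdan, D.: Character values and Hochschild homology, arXiv:1803.09442

[4] Colmez, P.: Représentations triangulines de dimension 2, *Astérisque 319*, 2008

[5] Diepholz, R.: Characters of locally analytic representations of $p$-adic reductive groups, arXiv:0908.2878

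[6] Dixon, J. D., du Sautoy, M. P. F., Mann, A., Segal, D.: *Analytic pro-$p$ groups*, 2nd ed., Cambridge University Press, 1999

[7] Dospinescu, G., Paškūnas, V., Schraen, B.: Infinitesimal characters in arithmetic families, arXiv:2012.01041

[8] Dospinescu, G., Paškūnas, V., Schraen, B.: Gelfand-Kirillov dimension and the $p$-adic Jacquet-Langlands correspondence, arXiv:2201.12922

[9] Harish-Chandra: A submersion principle and its applications, *Collected Papers IV*, Springer, 1984

[10] Howe, R.: The Fourier transform and germs of characters (case of $\mathrm{GL}_n$ over a $p$-adic field), *Math. Ann. 208*, 1974

[11] Kashiwara, M.: Character, character cycle, fixed point theorem and group representations, *Adv. Stud. Pure Math. 14*, 1988

[12] Kashiwara, M., Schapira, P.: Deformation quantization modules, *Astérisque 345*, 2012

[13] Kisin, M.: Deformations of $G_{\mathbb Q_p}$ and $\mathrm{GL}_2(\mathbb Q_p)$ representations, *Astérisque 330*, 2010

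[14] Lazard, M.: Groupes analytiques $p$-adiques, *Publ. Math. IHÉS 26*, 1965

[15] Liu, R., Xie, B., Zhang, Y.: Locally analytic vectors of unitary principal series of $\mathrm{GL}_2(\mathbb Q_p)$, *Ann. Sci. ÉNS 45*, 2012

[16] Orlik, S., Strauch, M.: On Jordan-Hölder series of some locally analytic representations, *J. Amer. Math. Soc. 28*, 2015

[17] Paškūnas, V.: The image of Colmez's Montreal functor, *Publ. Math. IHÉS 118*, 2013

[18] Schneider, P., Teitelbaum, J.: Algebras of $p$-adic distributions and admissible representations, *Invent. Math. 153*, 2003

[19] Sorgdrager, R.: Gelfand-Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units, arXiv:2602.08856

[20] Zábrádi, G.: Generalized Robba rings, with an appendix by P. Schneider, arXiv:1006.4690
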